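\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\pP}{\oplus\mathrm{P}}
\newcommand{\dspace}{\mathrm{DSPACE}}
\newcommand{\enp}{\mathrm{E}^{\mathrm{NP}}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\begin{titlepage}
\title{Superlinear circuit lower bounds in space $n^{1-\eps}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for some $\eps>0$ there is a language in $\pP$ that is
decidable in deterministic space $n^{1-\eps}$, hence in time
$2^{O(n^{1-\eps})}$, and has no Boolean circuits of linear size. The
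superlinear lower bound that follows from the recent refutation of the
exponential time hypothesis is for the much larger class $\enp$.

More precisely, for every $c$ up to
$\Omega(\sqrt{\log n}/(\log\log n)^2)$ we give a specific function that
is computable in space $n^{1-\Omega(1/(c^2\log^3 2c))}$ and needs more
than $cn$ gates at every large input length.

As an application, either P has no linear-size circuits, or a fixed
language in $\pP\cap\dspace(n)$ needs circuits of size $n^{1+\delta}$
for some $\delta>0$.
\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction and our results}\label{s-intro}

Exhibiting a function that needs Boolean circuits of superlinear size is
one of the oldest goals of complexity theory. Progress is measured by
how easy the hard function is to compute. For functions in P, forty
years of work have moved the bound from $3n-o(n)$ \cite{Blu84} to
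$3.1n-o(n)$ \cite{LY22}, and recently to $3.5n-o(n)$ \cite{MS26}. At
the other end, one can defeat all circuits of size $s$ by enumerating
them, as in \cite{Kan82}. This takes space about $s\log s$, so a
superlinear bound obtained in this way costs time $2^{\omega(n\log n)}$.

Williams \cite{Wil13} showed how to reach single-exponential time by
means of satisfiability algorithms. Jahanjou, Miles, and Viola
\cite{JMV13} made his connection tight enough to preserve linear size.
In particular, if the exponential time hypothesis (ETH) fails, then
$\enp$ has no linear-size circuits. In October 2026, OpenAI
\cite{Ope26} and Claude (Anthropic) \cite{Cla26} refuted ETH; see also
\cite{MP26}. As a consequence, $\enp$ needs circuits of size
$\Omega(n\sqrt{\log n})$ at infinitely many lengths
\cite[Corollary 1.4]{Ope26}. Wu and Wang \cite{WW26} extend this bound
to richer gates, and \cite{CGGM26} gives a recent account of the area.

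\medskip

This route has two built-in costs. Its hard function lists a satisfying
assignment of an exponentially long formula, and an NP oracle is used to
find that assignment. Also, it ends in the nondeterministic time
hierarchy, which yields hardness only infinitely often. Jahanjou, Miles,
and Viola raised the problem of replacing $\enp$ by NE, and suggested
doing so through a linear-size version of the easy-witness lemma
\cite{IKW02}.

\subsection{Our results}\label{s-results}

We remove the oracle and the nondeterminism, and we go below exponential
time by a polynomial factor in the exponent. Circuits have fan-in two
over the full binary basis, and size is the number of gates. Logarithms
are in base 2.

\begin{restatable}[Main]{theorem}{tmain}\label{t-main}
There are $\eps>0$ and a language in $\pP\cap\dspace(n^{1-\eps})$ that
has no circuits of size $O(n)$.
\end{restatable}

The language is decidable in deterministic time $2^{O(n^{1-\eps})}$. So
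neither E nor NE has linear-size circuits, which gives the conclusion
sought in \cite{JMV13} without an easy-witness lemma. Note that the
workspace is polynomially smaller than the circuits being ruled out.

Theorem~\ref{t-main} is derived from a lower bound for one specific
family of functions, which solve many instances of a single problem at
once. We \emph{encode a list} of binary strings by replacing each bit
$b$ with $1b$, writing $01$ after each string, and appending zeros up to
the desired length. The all-zero string encodes the empty list. For a
language $Q$ and integers $m\le n$, define $Q_{n,m}:\zo^n\to\zo$ by
\[
Q_{n,m}(W)=1\iff
\begin{array}{l}
W\text{ encodes a list in which every string }\tau\\
\text{has }|\tau|<m\text{ and }\tau\,1\,0^{m-1-|\tau|}\in Q.
\end{array}
\]

\begin{restatable}[Batches are hard]{theorem}{tbatch}\label{t-batch}
There are a language $Q\in\pP\cap\dspace(n)$ and a constant
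$0<\eta\le1/2$ such that the following holds for all sufficiently large
$n$. Let $c$ be an integer with
$1\le c\le\eta\sqrt{\log n}/(\log\log n)^2$, let
$\delta:=\eta/(c^2\log^3 2c)$, and let $n^{1-\delta}\le m\le n$. Then
$Q_{n,m}$ has no circuit of size $cn$.
\end{restatable}

The function $Q_{n,m}$ is computable in space $O(m)$. It is also
computable in $\pP$, since parities of counts can be multiplied. Thus
for every constant $c$ we get a specific language in
$\pP\cap\dspace(n^{1-\Omega(1)})$ that needs more than $cn$ gates at
\emph{every} large length. At the other end of the trade-off, $Q_{n,n}$
is computable in linear space and needs
$\Omega(n\sqrt{\log n}/(\log\log n)^2)$ gates at every large length.

\paragraph{Polynomial time, or a polynomial gain.}
The hypothesis that all of P has linear-size circuits is attributed to
Kolmogorov; see \cite{Lip94}. We show that it can hold only if the
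lower bound for $Q$ improves by a polynomial factor. No bound of the
form $n^{1+\delta}$ is known even for $\enp$.

\begin{restatable}{theorem}{tdich}\label{t-dich}
At least one of the following holds.
\begin{enumerate}[(1)]
\item Some language in $\mathrm{P}$ has no circuits of size $O(n)$.
\item There is $\delta>0$ such that the language $Q$ of
Theorem~\ref{t-batch} needs more than $n^{1+\delta}$ gates at every
large length $n$.
\end{enumerate}
\end{restatable}

\paragraph{What is not proved.}
We do not obtain a superlinear bound for P or NP. The constant $\eps$ in
Theorem~\ref{t-main} comes from the case analysis of
Theorem~\ref{t-dich}, and we cannot name it. The constants in
Theorem~\ref{t-batch} are effective. Finally, our gain is in the class
and in holding at all lengths. Our largest unconditional size bound is a
factor $(\log\log n)^2$ below the bound for $\enp$.

\subsection{Techniques}\label{s-techniques}

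\paragraph{Background: cutting a network.}
Consider $K$ processors joined by $M$ links, each link carrying one bit.
Every processor has a predicate on its links, and we want the parity of
the number of assignments that satisfy all the predicates. If the links
form an expander, every balanced cut contains $\Omega(M)$ of them. The
refutations of ETH \cite{Ope26,Cla26} get around this by rewriting the
count as a sum of other counts. Each term has a cheap cut, and different
terms have different cuts. Our Lemma~\ref{l-split} is an identity of the
same kind, and that idea is theirs. We prove the lemma from scratch
because we need a particular form of it. We use no satisfiability
algorithm and no hierarchy theorem.

\paragraph{Polynomially many pieces.}
We need to cut the network into $M^{\Omega(1)}$ pieces while only a small
fraction of $M$ bits passes between them. To do so we name the
processors by vectors with $D$ coordinates over an alphabet of size
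$t=K^{1/D}$. Each coordinate partitions the processors into $t$ pieces.

We view the links as a permutation matrix over $\F$ and write it as the
sum of a low-rank matrix and a matrix that changes only about $\sqrt D$
coordinates. This is the argument of Croot, Lev, and Pach \cite{CLP17},
in the role it plays in results on non-rigidity \cite{AW17,DE19}. The
condition that both ends of every link agree is a minor of the
permutation matrix; representing wires by minors is familiar from
matchgates \cite{Val02}. When we expand the minor, every surviving term
has a coordinate that changes on only about $M/\sqrt D$ of its entries.
We cut that term along that coordinate. The saving depends on $D$ and
not on $t$, so for constant $D$ we get polynomially many pieces.

\paragraph{A network that evaluates its own pieces.}
The language $Q$ asks for the value of one piece of one particular
network. That network receives the description of a circuit $C$. It
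computes the sum produced by cutting \emph{itself} into pieces, with $C$
used in place of $Q_{n,m}$, and then it adds $1$. If $C$ is correct, the
value of the network equals itself plus $1$.

The difficulty is that the sizes must match. A circuit with $cn$ gates
has a description of $\Theta(cn\log n)$ bits, which is longer than its
input. So we run $T=\log^2 n$ copies of $C$ that share one description.
This takes $M=O(cnT)$ links, and the description becomes a lower-order
term. For $D$ slightly larger than $c^2$, the data seen by all the pieces
takes fewer than $nT$ bits, and so it fits into the inputs of the $T$
copies.

Diagonalizing against a short description that is part of the input is
a known device; see for example \cite{SW14}. Applying a hypothetical
circuit to the small instances of a self-reduction is the method of
\cite{AK10,LW13}.

\paragraph{Mass production.}
To get a single $\eps$ for all $c$, we ask whether a circuit can be
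evaluated on a batch of inputs at linear total cost. This is a
polynomial-time version of mass production \cite{Uhl74}. If it cannot,
we have a hard language in P. If it can, then the batch $Q_{n,m}$ is hard
only because a circuit for $Q$ on $m$ bits does not fit in $n$ bits, and
$n$ is polynomially larger than $m$.

\paragraph{Organization.}
\S\ref{s-shifts} decomposes the permutation matrices, and
\S\ref{s-split} uses this to split a network. \S\ref{s-routing} shows how
to send messages over fixed links. \S\ref{s-together} proves
Theorem~\ref{t-batch}, and \S\ref{s-exponent} deduces Theorems
\ref{t-dich} and \ref{t-main}.

\section{Shifts are local up to low rank}\label{s-shifts}

From here on, matrices and sums of Boolean values are over $\F$. Given
integers $r\ge1$ and $h\ge2$, we set
\[
t:=2^r,\qquad D:=h^2,\qquad V:=(\F^r)^D,\qquad K:=|V|=t^D,
\]
and we let $q$ be the least positive integer with $2^{q^2}\ge h^2$. An
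element $u\in V$ has $D$ coordinates $u_1,\dots,u_D\in\F^r$. For $v\in V$
let $X_v$ be the $V\times V$ matrix with $X_v(u,u')=1$ iff $u'=u+v$.

\begin{lemma}\label{l-shift}
For every $v\in V$ we can write $X_v=L_v+R_v$ so that:
\begin{enumerate}
\item If $L_v(u,u')=1$, then $u$ and $u'$ differ in at most $hq$
coordinates.
\item If $L_v(u,u')=1$ or $R_v(u,u')=1$, then $u'_i\in\{u_i,u_i+v_i\}$
for every $i$.
\item $R_v$ has rank at most $2K/h$.
\item Each entry of $L_v$ and $R_v$ is computable in space $O(\log K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v^i\in V$ agree with $v$ in coordinate $i$ and be zero elsewhere.
Let $N_i:=I+X_{v^i}$, and let $N_J:=\prod_{i\in J}N_i$ for
$J\subseteq[D]$. The $N_i$ commute, $N_i^2=0$, and
$X_v=\prod_i(I+N_i)=\sum_J N_J$. Put $\rho:=hq$ and define
\[
L_v:=\sum_{|J|\le\rho}N_J,\qquad R_v:=\sum_{|J|>\rho}N_J .
\]
The matrix $N_J$ is the sum, over $J'\subseteq J$, of the shift by
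$\sum_{i\in J'}v^i$. This gives Items 1, 2, and 4.

For Item 3, let $d\le D$ be the number of nonzero coordinates of $v$. If
$d=0$ then $R_v=0$. Otherwise, $R_v$ is block diagonal with one block for
each of the $K/2^d$ cosets of the span of the $v^i$. The group algebra of
this span is $\F[\xi_1,\dots,\xi_d]/(\xi_1^2,\dots,\xi_d^2)$, where the
$\xi$'s are the nonzero $N_i$. Each block is the operator of
multiplication by the sum of all monomials of degree more than $\rho$.

This operator maps each monomial of degree at least $(d-\rho)/2$ into the
span of the monomials of degree more than $(d+\rho)/2$. So its rank is at
most the number of monomials whose degree differs from $d/2$ by more than
$\rho/2$. By Hoeffding's inequality, that number is at most
\[
2\cdot2^d e^{-\rho^2/(2d)}\le 2\cdot 2^d e^{-q^2/2}\le 2\cdot 2^d/h .
\]
Summing over the blocks gives Item 3.
\end{proof}

\section{Splitting a network}\label{s-split}

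\begin{definition}\label{d-network}
Fix an integer $B\ge1$. The elements of $V$ are called
\emph{processors}. For every ordered pair $(u,u')\in V^2$, including
$u=u'$, there is a \emph{bundle} of $B$ \emph{links} from $u$ to $u'$.
The number of links is $M:=K^2B$. Each link has two \emph{ports}, a
\emph{tail} at $u$ and a \emph{head} at $u'$.

A \emph{network} $\phi$ assigns to each processor $u$ a Boolean predicate
$\phi_u$ on the bits at its $2KB$ ports. Its \emph{value} $\val(\phi)$ is
the parity of the number of assignments of bits to the links that satisfy
every $\phi_u$.
\end{definition}

Order $\F^r$ lexicographically, and set
\[
\alpha:=(q+2)/h,\qquad N:=2M/t^2 .
\]
The terms of our decomposition are indexed by the following objects,
which do not depend on the predicates.

\begin{definition}\label{d-plan}
A \emph{plan} $\gamma$ consists of an integer
$\kappa_{jj'}\in\{0,\dots,N\}$ for each pair $j<j'$ in $\F^r$, and a
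vector $k^j=(k^j_0,\dots,k^j_D)\in\{0,\dots,M\}^{D+1}$ for each
$j\in\F^r$, such that
\[
\sum_{j<j'}\kappa_{jj'}\le\alpha M\qquad\text{and}\qquad
\sum_j k^j_0\le 2M/h .
\]
The set of plans is $\Gamma$. The \emph{direction} of $\gamma$ is the
least $i\in[D]$ that minimizes $\sum_j k^j_i$, and its \emph{pieces} are
the sets $V_j:=\{u:u_i=j\}$.

An \emph{interface} for $\gamma$ is a tuple $z=(z_{jj'})_{j<j'}$ of
binary strings, where $z_{jj'}$ has length
$\lambda_{jj'}:=\lceil\log\binom{N}{\kappa_{jj'}}\rceil$. We write $z_j$
for the concatenation of the $t-1$ strings that have $j$ as one of their
two indices.
\end{definition}

Let $H$ denote the binary entropy function.

\begin{lemma}\label{l-split}
Suppose that $\alpha\le1/2$.
\begin{enumerate}
\item For every plan, an interface has total length at most
$H(\alpha)M+t^2$, and each $z_j$ has length at most $2M/t$.
\item For every network $\phi$ there are Boolean functions
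$\psi_{\gamma,j}$ such that
\[
\val(\phi)=\sum_{\gamma\in\Gamma}\ \sum_{z}\ \prod_{j\in\F^r}
\psi_{\gamma,j}(z_j),
\]
where $z$ ranges over the interfaces for $\gamma$.
\item The value $\psi_{\gamma,j}(z_j)$ is the parity of the number of
strings of length $O((M/t)\log M)$ that pass a certain test. Given
$r,h,B,\gamma,j,z_j$, the test runs in time $\poly(M)$ and space
$O((M/t)\log M)$, and it makes oracle calls only to the predicates
$\phi_u$ with $u\in V_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are fewer than $t^2/2$ pairs $j<j'$, and $Nt^2/2=M$. Hence
\[
\prod_{j<j'}\binom{N}{\kappa_{jj'}}\le
\binom{M}{\sum\kappa_{jj'}}\le 2^{H(\alpha)M}.
\]
Rounding up adds at most $t^2$ bits. Also $\lambda_{jj'}\le N$, so
$|z_j|\le tN=2M/t$. This proves Item 1.

\paragraph{Links as minors.}
Say that the $\beta$th link from $u$ to $u+v$, and both of its ports, have
\emph{class} $(v,\beta)$. Each processor has one tail and one head of each
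class. Let $X$ be the $M\times M$ matrix, with rows indexed by tails and
columns by heads, that has a $1$ exactly where the tail and the head
belong to the same link. It is block diagonal, and the block of class
$(v,\beta)$ is $X_v$. Applying Lemma~\ref{l-shift} to each of the $KB$
blocks gives $X=L+R$, where $R$ has rank at most $2M/h$.

For a set $S$ of tails and a set $S'$ of heads, let $\Phi(S,S')$ be the
product of all the $\phi_u$ when the ports in $S\cup S'$ carry $1$ and the
other ports carry $0$. If $|S|=|S'|$, then the minor $\det X[S,S']$ is $1$
exactly when $S$ and $S'$ come from the same set of links. Therefore
\[
\val(\phi)=\sum_{|S|=|S'|}\det\big((L+R)[S,S']\big)\cdot\Phi(S,S').
\]

A \emph{matching} $f$ is a set of (tail, head) pairs, no two of which
share a port, where each pair is labeled $L$ or $R$ and the matrix named
by the label has a $1$ at that pair. Write $\Phi(f):=\Phi(S,S')$, where
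$S$ and $S'$ are the tails and heads used by $f$. In characteristic 2 the
determinant has no signs, so expanding it gives
\begin{equation}\label{e-matchings}
\val(\phi)=\sum_f\Phi(f).
\end{equation}

\paragraph{Discarding matchings with many $R$-pairs.}
The \emph{profile} of $f$ is the vector $(k_0,k_1,\dots,k_D)$, where $k_0$
is the number of $R$-pairs and, for $i\ge1$, $k_i$ is the number of
$L$-pairs whose two processors differ in coordinate $i$.

Fix $S$, $S'$, and $k_0$. The parity of the number of matchings on exactly
these ports with $k_0$ pairs labeled $R$ is
\[
\sum_{\substack{S_0\subseteq S,\ S_0'\subseteq S'\\ |S_0|=|S_0'|=k_0}}
\det R[S_0,S_0']\cdot\det L[S\setminus S_0,S'\setminus S_0'] .
\]
This is zero when $k_0$ exceeds the rank of $R$. Since $\Phi(f)$ depends
only on $S$ and $S'$, we may restrict \eqref{e-matchings} to matchings
with $k_0\le2M/h$.

\paragraph{The plan of a matching.}
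Let $f$ be such a matching, and let $i\in[D]$ be the least index that
minimizes $k_i$. By Item 1 of Lemma~\ref{l-shift} we have
$k_1+\dots+k_D\le hqM$, and so $k_i\le qM/h$. Partition the processors
into the pieces $V_j=\{u:u_i=j\}$. A pair of $f$ is \emph{crossing} if its
two ports lie in different pieces. The number of crossing pairs is at
most $k_0+k_i\le\alpha M$.

A pair whose ports lie in pieces $j\le j'$ is \emph{owned} by $j$. Let
$f_j$ be the set of pairs owned by $j$, and let $k^j$ be its profile. For
$j<j'$, let $Z_{jj'}$ be the set of ports in $V_{j'}$ that are used by
$f_j$, and let $\kappa_{jj'}:=|Z_{jj'}|$.

Define $U_{jj'}$ to be the set of ports in $V_{j'}$ whose class
$(v,\beta)$ has $v_i=j+j'$. By Item 2 of Lemma~\ref{l-shift} we have
$Z_{jj'}\subseteq U_{jj'}$. The set $U_{jj'}$ has $2(K/t)^2B=N$ elements,
and for fixed $j'$ the sets $U_{jj'}$ are pairwise disjoint. Each crossing
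pair contributes one port to one set $Z_{jj'}$. So the $\kappa_{jj'}$ and
the $k^j$ form a plan, and its direction is $i$. We call it the plan of
$f$.

\paragraph{Factoring the sum.}
Now fix a plan $\gamma$ and sets $Z_{jj'}\subseteq U_{jj'}$ of sizes
$\kappa_{jj'}$. Call a matching $f_j$ \emph{suitable for $j$} if
\begin{enumerate}[(a)]
\item each of its pairs is owned by $j$, and its profile is $k^j$;
\item for each $j'>j$, the ports that it uses in $V_{j'}$ are exactly
those of $Z_{jj'}$; and
\item it uses no port of $\bigcup_{j'<j}Z_{j'j}$.
\end{enumerate}
If $f$ has this plan and these sets, then each of its parts $f_j$ is
suitable. Conversely, take one suitable $f_j$ for each $j$. They use
disjoint ports, by (b), (c), and the disjointness of the $U_{jj'}$. Their
union has profile $\sum_jk^j$, and so it has plan $\gamma$ and sets
$Z_{jj'}$.

The ports of $V_j$ used by the union are those used by $f_j$ together with
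$\bigcup_{j'<j}Z_{j'j}$. So the product $\prod_{u\in V_j}\phi_u$ depends
only on $f_j$ and on the sets $Z$ that have $j$ as an index. Define
$\psi_{\gamma,j}$ as the sum of this product over all suitable $f_j$. Then
the sum of $\Phi(f)$ over the matchings with the given plan and sets is
$\prod_j\psi_{\gamma,j}$.

Finally, represent $Z_{jj'}$ by its lexicographic index $z_{jj'}$ among
the subsets of $U_{jj'}$ of size $\kappa_{jj'}$. Set $\psi_{\gamma,j}:=0$
if some index in $z_j$ is out of range. Summing over $\gamma$ and $z$
proves Item 2.

For Item 3, note that every pair of $f_j$ has a port in $V_j$, and that
$V_j$ has $2M/t$ ports. So $f_j$ has a unique description that gives, for
each of these ports, either its partner and label or a mark saying that it
is unused. The test decodes the indices, using arithmetic on $O(N)$-bit
integers. It checks that the description is that of a suitable matching,
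using Item 4 of Lemma~\ref{l-shift}. It then evaluates the predicates.
\end{proof}

\section{Routing}\label{s-routing}

The links of a network are fixed in advance, but the wires of the circuit
that we will simulate are arbitrary. We reconcile the two by two-hop
routing, in the manner of \cite{VB81}.

A \emph{message system of load $b$} is a family $(\mu_{uu'})_{u,u'\in V}$
of binary strings such that $\sum_{u'}|\mu_{uu'}|\le b$ and
$\sum_{u'}|\mu_{u'u}|\le b$ for every $u$. The \emph{messages of $u$} are
the strings $\mu_{uu'}$ and $\mu_{u'u}$ for $u'\in V$.

\begin{lemma}\label{l-routing}
Let $B:=4(\lceil b/K\rceil+2K)$. There is a test for each processor, on
the bits at its ports, such that the link assignments passing all the
tests are in bijection with the message systems of load $b$. Each
processor can run its test and recover its messages from its ports in time
$\poly(KB)$ and space $O(KB)$.
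\end{lemma}

\begin{proof}
Identify $V$ with the residues modulo $K$. For a string $\mu$ and
$w\in V$, let $\mu^w$ be the subsequence of $\mu$ at the positions
congruent to $w$. We encode a message system as follows. The first half of
the bundle from $u$ to $w$ holds the list $(\mu^w_{uu'})_{u'\in V}$. The
second half of the bundle from $w$ to $u'$ holds the list
$(\mu^w_{uu'})_{u\in V}$. Each list has $K$ strings of total length at
most $b/K+K$, so its encoding fits in $B/2$ bits.

A processor makes three checks.
\begin{itemize}
\item As a sender, it checks that its outgoing first halves arise in this
way from $K$ strings of total length at most $b$.
\item As a relay, it checks that its outgoing second halves are the
regrouping of its incoming first halves.
\item As a receiver, it checks that the strings in its incoming second
halves have total length at most $b$.
\end{itemize}
An assignment passes all the checks iff it encodes a message system of
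load $b$, and that system is unique. A processor recovers its messages by
interleaving the subsequences.
\end{proof}

\section{Putting it together}\label{s-together}

We now prove Theorem~\ref{t-batch}. The construction is self-referential,
so the order of the definitions matters. We first fix the numerical
parameters, which determine the plans. We then fix the format of the
inputs to $Q$, then the network, and last the language $Q$ itself.

\tbatch*

\begin{proof}
Let $A$ be a large integer constant. For positive integers $n$ and $c$,
put $k:=\lceil\log 2c\rceil$ and
\begin{gather*}
\ell:=\lceil\log n\rceil,\qquad
h:=Ack\lceil\sqrt k\,\rceil,\qquad D:=h^2,\qquad
r:=\Big\lfloor\frac{\log n}{4D}\Big\rfloor,\qquad t:=2^r,\qquad K:=t^D,\\
T:=\ell^2,\qquad g:=\lceil 4cn/K\rceil,\qquad b:=5gT+K^2 .
\end{gather*}
Take $B$ from Lemma~\ref{l-routing}, and take $q,\alpha,M,\Gamma$ as in
\S\ref{s-shifts} and \S\ref{s-split}. Call $(n,c)$ \emph{good} if
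$t\ge\ell^8$ and $n$ exceeds a sufficiently large absolute constant. Until
the last paragraph of the proof we assume that $(n,c)$ is good. Then
$K\le n^{1/4}$ and $c\le\sqrt\ell$, and
\begin{equation}\label{e-links}
M\le4Kb+12K^3\le 80cnT+20KT+16K^3\le81cnT .
\end{equation}

We have $q=O(\sqrt{\log h})$, and hence
$H(\alpha)\le\alpha\log(e/\alpha)=O((\log h)^{3/2}/h)$. Moreover
$h\ge Ack^{3/2}$ and $\log h=O(k\log A)$. So we can fix $A$ such that, for
every $c$,
\begin{equation}\label{e-entropy}
\alpha\le1/2\qquad\text{and}\qquad H(\alpha)\le\frac1{1000c}.
\end{equation}

A plan consists of at most $t^2+t(D+1)$ integers, each at most $M\le n^2$.
It therefore takes fewer than $t^4\le K$ bits. We add one \emph{extra
plan} $\bot\notin\Gamma$, whose only interface is the empty one, and we
write every element of $\Gamma\cup\{\bot\}$ with exactly $K$ bits.

\paragraph{Describing a circuit.}
Let $C$ be a circuit with $n$ inputs and at most $cn$ gates. By adding at
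most $2cn$ copy gates we can make every fan-out at most $2$. The number of
nodes, counting the inputs, is then at most $4cn$. Add isolated constant
gates so that there are exactly $Kg$ nodes. Number the nodes with the
inputs first, and give $g$ consecutive nodes to each processor.

For each node of processor $u$, record its operation, its at most four
neighbors, and whether it is the output. This takes $10\ell$ bits per
node. Call the resulting string $x_u$. The \emph{description} of $C$ is
$x=(x_u)_{u\in V}$, and it has length $10Kg\ell\le50cn\ell$.

\paragraph{Tasks and their layout.}
Let $x$ be any string of this length, let $\gamma\in\Gamma$, and let $z$
be an interface for $\gamma$. For $j\in\F^r$, the \emph{task} $\tau_j$ is
the concatenation of
\begin{itemize}
\item a header of $2K$ bits that holds $n$ and $c$ in self-delimiting
form, followed by $\gamma$ and $j$;
\item the strings $x_u$ for $u\in V_j$; and
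\item the string $z_j$.
\end{itemize}
By Lemma~\ref{l-split}, inequality \eqref{e-links}, and
$\sqrt t\ge\ell^4$, we have
\begin{equation}\label{e-task}
|\tau_j|\le 2K+|x|/t+2M/t<n/\sqrt t .
\end{equation}

Each bit of $x$ occurs in one task, and each bit of $z$ occurs in two. In
the list encoding a task takes $2(|\tau_j|+1)$ bits. By \eqref{e-links}
and \eqref{e-entropy}, the $t$ tasks together take at most
\[
2t(2K+1)+2|x|+4\big(H(\alpha)M+t^2\big)\le o(nT)+0.324\,nT\le nT/2
\]
bits. Pack the tasks, in order, into lists of encoded length $n$, starting
a new list when the next task does not fit. By \eqref{e-task} each task
takes at most $n/2$ bits, so every list but the last is more than half
full. Hence $T$ lists suffice. Call their encodings
\[
W_1(\gamma,x,z),\dots,W_T(\gamma,x,z)\in\zo^n,
\]
where unused lists are empty. For $\gamma=\bot$, let all $T$ lists be
empty.

The packing depends only on the lengths of the tasks, which are determined
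by $\gamma$. So once $\gamma$ is fixed, each of the $nT$ \emph{positions}
in $W_1,\dots,W_T$ holds a known constant, a known bit of $x$, or a known
bit of $z$. Each bit of $x$ occupies at most one position, and each bit of
$z$ occupies exactly two. This layout can be computed from $\gamma$, one
position at a time, in time $\poly(n)$ and space $O(M/t)$.

\paragraph{The network.}
We define a network $\phi^x$ in which the predicate of $u$ depends on $x$
only through $x_u$. Each processor runs the test of
Lemma~\ref{l-routing}, so we can describe the rest of its predicate in
terms of messages.

The \emph{state} of $u$ is an element $\gamma_u\in\Gamma\cup\{\bot\}$
together with $gT$ bits, which are values for its $g$ nodes in each of $T$
copies of the circuit. The value of input node $p$ in copy $a$ stands for
position $p$ of $W_a$, and we say that the processor with that node
\emph{holds} the position. Using the layout of $\gamma_u$, the message
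from $u$ to $u'$ is required to consist of the following, in this order.
\begin{enumerate}
\item The plan $\gamma_u$.
\item If $u'=u$, the $gT$ values in the state of $u$.
\item For each wire from a node of $u$ to a node of $u'$, in lexicographic
order, the $T$ values of its source.
\item For each bit of $z$ whose first position is held by $u$ and whose
second position is held by $u'$, in order, the value at the first
position.
\item Each bit of $x_u$ whose position is held by $u'$, in order.
\end{enumerate}
Processor $u$ reads its state from $\mu_{uu}$ and checks that all its
outgoing messages are as required. It checks that every incoming message
starts with $\gamma_u$, and it parses these messages using $\gamma_u$ and
$x_u$. It then checks that
\begin{itemize}
\item each of its gates has the right value in each copy;
\item each position that it holds agrees with the constant prescribed by
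the layout, or with the bit received for it in part 4 or part 5, if there
is one; and
\item the output node, if $u$ has it, has value $1$ in each copy.
\end{itemize}
It rejects if any of this is ill-formed. The predicate $\phi^x_u$ is
computable from $n,c,u,x_u$ in time $\poly(n)$ and space $O(M/t)$.

Suppose that $x$ describes a circuit $C$. Under the rules above, a
processor sends at most $K^2+gT+2gT+gT+10g\ell\le b$ bits. It receives at
most $K^2+gT+2gT+gT\le b$ bits, because each position receives at most one
bit in parts 4 and 5. So the bound on the load excludes none of the
intended message systems.

In an accepted message system, all processors have the same plan $\gamma$.
The input nodes hold $W_1(\gamma,x,z),\dots,W_T(\gamma,x,z)$ for a unique
interface $z$. The gates hold the correct values, and all $T$ outputs are
$1$. Conversely, each pair $(\gamma,z)$ for which $C$ accepts all $T$
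strings determines exactly one accepted message system. Hence
\begin{equation}\label{e-simulate}
\val(\phi^x)=\sum_{\gamma\in\Gamma\cup\{\bot\}}\ \sum_z\
\prod_{a=1}^T C\big(W_a(\gamma,x,z)\big).
\end{equation}

\paragraph{The language $Q$.}
An input of length $m$ is rejected unless it has the form $\tau10\cdots0$,
where $\tau$ has the format of a task for a good pair $(n,c)$ and
$m\ge n/\sqrt t$. If it has this form, then $\tau$ specifies a plan
$\gamma\in\Gamma$, an index $j$, the strings $x_u$ for $u\in V_j$, and a
string $z_j$. These strings $x_u$ determine the predicates $\phi^x_u$ for
$u\in V_j$, which are all that the function $\psi_{\gamma,j}$ of
Lemma~\ref{l-split} depends on. The input is in $Q$ iff
$\psi_{\gamma,j}(z_j)=1$.

The condition $m\ge n/\sqrt t$ implies $n\le m^2$. It also implies, by
\eqref{e-links}, that
\[
(M/t)\log M=O(n\ell^{3.5}/t)=O(m).
\]
So by Item 3 of Lemma~\ref{l-split}, membership in $Q$ is the parity of
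the number of $O(m)$-bit strings that pass a test running in time
$\poly(m)$ and space $O(m)$. Thus $Q$ is in $\pP$ and is decidable in
linear space.

\paragraph{The contradiction.}
Let $n/\sqrt t\le m\le n$. Suppose that a circuit $C$ of size at most $cn$
computes $Q_{n,m}$, and let $x$ be its description.

Fix $\gamma\in\Gamma$ and an interface $z$. By \eqref{e-task} every task
is shorter than $m$, and every task occurs in exactly one of the $T$
lists. Therefore
\[
\prod_{a=1}^T C\big(W_a(\gamma,x,z)\big)=\prod_j\psi_{\gamma,j}(z_j),
\]
where the $\psi_{\gamma,j}$ are the functions that Lemma~\ref{l-split}
gives for the network $\phi^x$. The extra plan $\bot$ contributes exactly
$1$ to \eqref{e-simulate}, because $Q_{n,m}$ accepts the empty list. So
\eqref{e-simulate} and Item 2 of Lemma~\ref{l-split} give
\[
\val(\phi^x)=1+\sum_{\gamma\in\Gamma}\sum_z\prod_j\psi_{\gamma,j}(z_j)
=1+\val(\phi^x),
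\]
which is impossible.

\paragraph{The range of the parameters.}
It remains to choose $\eta$. We have $D\le32A^2c^2\log^3 2c$. Let
$\eta:=1/(512A^2)$, so that $\delta\le1/(16D)$. If
$c\le\eta\sqrt{\log n}/(\log\log n)^2$, then $\log2c\le\log\log n$, and so
$D\le\log n/(40\log\log n)$. For large $n$ this gives
$t\ge n^{1/(4D)}/2\ge\ell^8$, so $(n,c)$ is good. Since $t\ge2$, we also
have $t^2\ge n^{1/(4D)}$, and thus $\sqrt t\ge n^\delta$. Therefore
$m\ge n^{1-\delta}$ implies $m\ge n/\sqrt t$.
\end{proof}

\section{From batches to a fixed exponent}\label{s-exponent}

We use the following problem in P, which we call \emph{batch evaluation}.
An input of length $2n$ has two halves. The first half describes a circuit
$C'$ with $m\le n$ inputs, with its gates in topological order, and is
padded to $n$ bits. The second half is a string $W\in\zo^n$. The input is
accepted iff $W$ encodes a list in which every string $\tau$ has
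$|\tau|<m$ and $C'(\tau10^{m-1-|\tau|})=1$. Inputs of any other form are
rejected. A circuit with $s\ge m$ gates is described with $O(s\log s)$
bits.

\tdich*

\begin{proof}
If batch evaluation has no circuits of linear size, then (1) holds.
Otherwise there is an integer $c$ such that, for every $n$, batch
evaluation on inputs of length $2n$ has a circuit of size $cn$. Let
$\delta\le1/2$ be the constant that Theorem~\ref{t-batch} associates with
$c$.

Let $m$ be large, and suppose that $Q$ has a circuit $C'$ of size at most
$m^{1+\delta}$ on inputs of length $m$. Put
$n:=\lfloor m^{1/(1-\delta)}\rfloor$, so that $n^{1-\delta}\le m\le n$.
Since $1/(1-\delta)>1+\delta$, the $O(m^{1+\delta}\log m)$ bits that
describe $C'$ fit in $n$ bits. Hardwire them into the circuit for batch
evaluation. The result has size at most $cn$ and computes $Q_{n,m}$,
contradicting Theorem~\ref{t-batch}. Hence (2) holds.
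\end{proof}

To bound the space needed for batch evaluation we use a result of Williams
\cite[\S4.1]{Wil25}; see also \cite{Sha25}. It states that, given a
topologically ordered circuit of fan-in two and an input to it, of total
length $n$, the output can be computed in space $\sqrt n\cdot\poly\log n$.
This is the only nonelementary result that we use, and it is not needed
for the time bound $2^{O(n^{1-\eps})}$.

\tmain*

\begin{proof}
Batch evaluation is in $\mathrm{P}\subseteq\pP$. It is also in
$\dspace(n^{2/3})$: we evaluate $C'$ on one string of the list at a time,
and each bit of the padded string can be found in logarithmic space. So if
batch evaluation has no linear-size circuits, we are done with
$\eps=1/3$.

Otherwise, the proof of Theorem~\ref{t-dich} gives $0<\delta\le1/2$ such
that $Q$ needs more than $m^{1+\delta}$ gates at every large length $m$.
Fix a rational $\eps$ with $0<\eps\le\delta/2$. Let $Q'$ consist of the
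strings, of any length $n$, whose first $\lceil n^{1-\eps}\rceil$ bits
form a string in $Q$. Then $Q'\in\pP\cap\dspace(n^{1-\eps})$. Fixing the
remaining bits turns a circuit for $Q'$ into a circuit for $Q$. So for all
large $n$, the language $Q'$ needs more than $n^{(1-\eps)(1+\delta)}$
gates, and $(1-\eps)(1+\delta)\ge(1-\delta/2)(1+\delta)>1$.
\end{proof}

\paragraph{Remarks on going further.}
It is open whether Theorem~\ref{t-main} holds for every $\eps<1$. Our
proof cuts a network into $K^{1/D}$ pieces and saves a factor of about
$\sqrt D$ on the interface, so a large saving forces large pieces. To
reach P by the same argument, one would need a comparable saving with
pieces whose values are computable in polynomial time.

{\small
\begin{thebibliography}{CGGM26}

\bibitem[AK10]{AK10} E.~Allender and M.~Kouck\'y. Amplifying lower bounds
by means of self-reducibility. \emph{J.~ACM}, 57(3), 2010.

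\bibitem[AW17]{AW17} J.~Alman and R.~Williams. Probabilistic rank and
matrix rigidity. In \emph{STOC}, 2017.

\bibitem[Blu84]{Blu84} N.~Blum. A Boolean function requiring $3n$ network
size. \emph{Theoret.\ Comput.\ Sci.}, 28, 1984.

\bibitem[CGGM26]{CGGM26} N.~Chukhin, K.~Gajulapalli, A.~Golovnev, and
I.~Mihajlin. A little derandomization goes a long way: Unconditional
circuit lower bounds using low-degree PIT. arXiv:2611.07972, 2026.

\bibitem[Cla26]{Cla26} Claude (Anthropic). A $2^{o(n)}$ time algorithm for
3-SAT. Preprint, October 2026.

\bibitem[CLP17]{CLP17} E.~Croot, V.~Lev, and P.~Pach. Progression-free
sets in $\mathbb{Z}_4^n$ are exponentially small. \emph{Ann.\ of Math.},
185(1), 2017.

\bibitem[DE19]{DE19} Z.~Dvir and B.~Edelman. Matrix rigidity and the
Croot--Lev--Pach lemma. \emph{Theory of Computing}, 15, 2019.

\bibitem[IKW02]{IKW02} R.~Impagliazzo, V.~Kabanets, and A.~Wigderson. In
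search of an easy witness: Exponential time vs.\ probabilistic polynomial
time. \emph{J.~Comput.\ System Sci.}, 65(4), 2002.

\bibitem[JMV13]{JMV13} H.~Jahanjou, E.~Miles, and E.~Viola. Local
reductions. arXiv preprint, November 2013.

\bibitem[Kan82]{Kan82} R.~Kannan. Circuit-size lower bounds and
non-reducibility to sparse sets. \emph{Inform.\ and Control}, 55, 1982.

\bibitem[Lip94]{Lip94} R.~Lipton. Some consequences of our failure to
prove non-linear lower bounds on explicit functions. In \emph{Structure in
Complexity Theory}, 1994.

\bibitem[LW13]{LW13} R.~Lipton and R.~Williams. Amplifying circuit lower
bounds against polynomial time, with applications. \emph{Comput.\
Complexity}, 22(2), 2013.

\bibitem[LY22]{LY22} J.~Li and T.~Yang. $3.1n-o(n)$ circuit lower bounds
for explicit functions. In \emph{STOC}, 2022.

\bibitem[MP26]{MP26} N.~Mazor and R.~Pass. ECCC Technical Report TR26-347,
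November 2026.

\bibitem[MS26]{MS26} Mishra and Santhanam. Preprint, 2026. Cited as
reported in \cite{CGGM26}.

\bibitem[Ope26]{Ope26} OpenAI. The exponential time hypothesis is false.
Preprint, October 2026.

\bibitem[Sha25]{Sha25} Y.~Shalunov. Improved bounds on the space
complexity of circuit evaluation. arXiv:2504.20950, 2025.

\bibitem[SW14]{SW14} R.~Santhanam and R.~Williams. On uniformity and
circuit lower bounds. \emph{Comput.\ Complexity}, 23(2), 2014.

\bibitem[Uhl74]{Uhl74} D.~Uhlig. On the synthesis of self-correcting
schemes from functional elements with a small number of reliable elements.
\emph{Math.\ Notes}, 15, 1974.

\bibitem[Val02]{Val02} L.~Valiant. Quantum circuits that can be simulated
classically in polynomial time. \emph{SIAM J.~Comput.}, 31(4), 2002.

\bibitem[VB81]{VB81} L.~Valiant and G.~Brebner. Universal schemes for
parallel communication. In \emph{STOC}, 1981.

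\bibitem[Wil13]{Wil13} R.~Williams. Improving exhaustive search implies
superpolynomial lower bounds. \emph{SIAM J.~Comput.}, 42(3), 2013.

\bibitem[Wil25]{Wil25} R.~Williams. Simulating time with square-root
space. In \emph{STOC}, 2025. arXiv:2502.17779.

\bibitem[WW26]{WW26} M.~Wu and M.~Wang. Circuit lower bounds for extended
gate bases from subexponential counting. arXiv:2611.02560, 2026.

\end{thebibliography}
}

\end{document}
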